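\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}

\begin{document}

\title[Critical regularity for ergodicity]{The critical regularity for ergodicity of partially hyperbolic diffeomorphisms on Seifert manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a Seifert manifold with hyperbolic base, and more generally on a closed 3-manifold whose fundamental group is not virtually solvable, a conservative partially hyperbolic diffeomorphism is ergodic as soon as its derivative has modulus of continuity $(\log 1/t)^{-1}$. For every $a<1$ this fails for the modulus $(\log 1/t)^{-a}$, already for maps of unit tangent bundles that are isotopic to the identity.
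\end{abstract}

\maketitle

\section{Introduction}

The usual proof that a conservative partially hyperbolic diffeomorphism is ergodic has two steps, going back to Grayson, Pugh and Shub \cite{gps}: one establishes accessibility, and then runs a Hopf argument. When the center is one-dimensional, the second step works for all $C^2$ maps \cite{bw,rru}, and even for maps with H\"older derivative \cite{bw,brown}.

In dimension three the first step is often forced by the topology. Hammerlindl, Rodriguez Hertz and Ures \cite{hru} proved that a $C^2$ conservative partially hyperbolic diffeomorphism of a Seifert manifold is accessible and ergodic if it is isotopic to the identity. Fenley and Potrie \cite{fp1,fp2,fp3} have since extended this to every isotopy class on every closed 3-manifold whose fundamental group is not virtually solvable; see also \cite{fu} for accessibility without recurrence. Their results give accessibility for $C^1$ maps, but ergodicity only when the derivative is H\"older.

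Here we ask how much regularity ergodicity really needs. Say that a $C^1$ diffeomorphism is of class $C^{1,\omega}$ if, in a finite atlas, $\|Df(x)-Df(y)\|\le C\omega(d(x,y))$ for all nearby $x$ and $y$. Put
\[
\omega_a(t)=\frac1{(\log 1/t)^{a}},\qquad \omega_*(t)=\frac{\log\log\log (1/t)}{\log (1/t)} .
\]

\begin{theorem}\label{main}
Let $M$ be a closed 3-manifold whose fundamental group is not virtually solvable, for instance a Seifert manifold with hyperbolic base. Every conservative partially hyperbolic diffeomorphism of $M$ of class $C^{1,\omega_1}$ has the Kolmogorov property, and in particular is ergodic.
\end{theorem}

The modulus $\omega_1$ violates the Dini condition $\int_0\omega(t)\,dt/t<\infty$, and every Dini modulus is $o(\omega_1)$. Thus the theorem covers Dini derivatives, for which much of smooth ergodic theory survives (see \cite{dgt}), but it also covers maps without bounded distortion. The proof does not assume absolute continuity of the strong foliations, which can fail for $C^1$ maps \cite{ry}. The topology of $M$ enters only through the accessibility theorem of Fenley and Potrie, and the new part holds on any 3-manifold.

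\begin{theorem}\label{accerg}
An accessible conservative partially hyperbolic diffeomorphism of class $C^{1,\omega_1}$ of a closed 3-manifold has the Kolmogorov property.
\end{theorem}

The power of the logarithm cannot be lowered, even in the original setting of \cite{hru}.

\begin{theorem}\label{example}
Let $M$ be the unit tangent bundle of a closed orientable hyperbolic surface, or a finite cover of it. There is a conservative partially hyperbolic diffeomorphism of $M$ of class $C^{1,\omega_*}$ which is isotopic to the identity, accessible, and not ergodic.
\end{theorem}

\begin{corollary}
Let $M$ be as in Theorem \ref{example}, and let $a>0$. All conservative partially hyperbolic diffeomorphisms of $M$ of class $C^{1,\omega_a}$ are ergodic if and only if $a\ge1$. The same holds within the isotopy class of the identity.
\end{corollary}

We do not decide what happens for moduli strictly between $\omega_1$ and $\omega_*$.

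Theorems \ref{main} and \ref{accerg} are proved in Sections \ref{s.slab} and \ref{s.main}. We transport density points along strong leaves through dynamically defined neighborhoods, as in the julienne arguments of \cite{gps,bw,rru}. Bounded distortion is replaced by a second-order estimate in which only the squares of the errors must be summed. This principle comes from Kakutani's theorem on product measures, and was used for $g$-measures by Johansson and \"Oberg \cite{jo}.

Theorem \ref{example} is proved in Sections \ref{s.time}--\ref{s.example}. Earlier $C^1$ examples in a similar spirit are the fat horseshoe of Bowen \cite{bowen1}, the expanding maps of Quas \cite{quas}, and the minimal non-ergodic circle maps of Oliveira and da Rocha \cite{odr}. In our example ergodicity is lost in the center direction.

\section{Preliminaries}

\subsection{Partial hyperbolicity}
Throughout, $M$ is a closed connected 3-manifold. A $C^1$ diffeomorphism $f$ is \emph{partially hyperbolic} if there is a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into line bundles such that the functions $\lambda^\sigma_n(x)=\|Df^n|_{E^\sigma(x)}\|$ satisfy
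\[
\lambda^s_n<\min\{1,\lambda^c_n\},\qquad \lambda^u_n>\max\{1,\lambda_n^c\}
\]
for some $n\geq1$. The bundles $E^s$ and $E^u$ are tangent to invariant foliations $W^s$ and $W^u$. The map is \emph{accessible} if any two points are joined by a finite chain of stable and unstable arcs. It is \emph{conservative} if it preserves a smooth volume $m$.

\begin{theorem}[{\cite[Corollary 1.1]{fp3}}]\label{fp}
If $\pi_1(M)$ is not virtually solvable, then every $C^1$ conservative partially hyperbolic diffeomorphism of $M$ is accessible.
\end{theorem}

For maps of Seifert manifolds isotopic to the identity, this already follows from \cite[Theorem A]{bffp} and \cite[Theorem C]{fp1}.

A measurable set is \emph{essentially $u$-saturated} if it agrees with a union of unstable leaves up to a null set, and likewise for $s$. We call it \emph{doubly saturated} if it has both properties. The next lemma is classical; we recall the proof to show that it needs no regularity.

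\begin{lemma}\label{pinsker}
Let $f$ be conservative and partially hyperbolic. If every doubly saturated set is null or conull, then $f$ has the Kolmogorov property.
\end{lemma}

\begin{proof}
Take a refining sequence of finite partitions $\mathcal P$ with piecewise smooth boundaries and diameters tending to zero. Their forward tail $\sigma$-algebras generate the Pinsker algebra \cite{rokhlin}. By the Borel--Cantelli lemma, almost every $x$ satisfies $d(f^nx,\partial\mathcal P)>n^{-2}$ for large $n$. Every point of $W^s(x)$ then has eventually the same itinerary as $x$. Hence Pinsker sets are essentially $s$-saturated. Now apply the same argument to $f^{-1}$.
\end{proof}

\subsection{Distortion}
From here to the end of Section \ref{s.main}, $f$ is conservative, partially hyperbolic and of class $C^{1,\omega_1}$. These properties pass to the inverse and to iterates. The letter $C$ denotes constants that may change from line to line.

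Given unit vectors $e^\sigma\in E^\sigma(x)$, the \emph{chart of scale $r$ at $x$} is
\[
(w,u)\mapsto \exp_x\big(r(w_1e^s+w_2e^c+ue^u)\big),\qquad (w,u)\in\RR^2\times\RR .
\]
Fix $\alpha>0$ such that at the origin of these charts every direction with $|u|\le|w|$ makes an angle larger than $2\alpha$ with $E^u$. Passing to an iterate does not change the strong foliations, so we may assume the following, for both $f$ and $f^{-1}$.
\begin{enumerate}
\item[(a)] $3\lambda^s_1\le\min\{1,\lambda^c_1\}$ and $\lambda^u_1\ge3\max\{1,\lambda^c_1\}$.
\item[(b)] If $\angle(v,E^u)\ge\alpha$, then $\angle(Df^{-1}v,E^u)\ge2\alpha$ and $\|Df^{-1}v\|\ge3\|Df^{-1}|_{E^u}\|\,\|v\|$.
\item[(c)] $Df$ at least halves the angle between two lines close to $E^u$.
\end{enumerate}
Let $\cF_0$ be a smooth foliation by curves whose tangent field is very close to $E^u$. Put $\cF_t=f^t\cF_0$ for $t\geq0$, and $\cF_\infty=W^u$. All the $\cF_t$ are nearly tangent to $E^u$.

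\begin{lemma}\label{dist}
Let $r$ be small and let $\ell$ be an arc of $\cF_t$ of length $|\ell|\le\sqrt r$, with $t<\infty$. Then $|f^{-j}\ell|\le2^{-j}|\ell|$ for $0\le j\le t$, and the following hold.
\begin{enumerate}
\item For a subarc $J\subset \ell$, the ratios $Q_j=|f^{-j}J|/|f^{-j}\ell|$ satisfy
\[
|\log Q_{j+1}-\log Q_j|\le\frac C{j+\log(1/r)}\qquad(0\le j<t).
\]
The same bound holds for the logarithm of the ratio between $|f^{-j}J|$ and the distance between the endpoints of $f^{-j}J$.
\item Let $\ell'$ be an arc of $\cF_{t'}$, $t\le t'\le\infty$, that meets $\ell$ and has length at most $\sqrt r$. If the chord from $p\in\ell$ to $p'\in\ell'$ makes an angle at least $\alpha$ with $E^u$, then
\[
d(f^{-j}p,f^{-j}p')\le2^{j-t}\big(|f^{-j}\ell|+|f^{-j}\ell'|\big)\qquad(0\le j\le t).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The bound on lengths follows from (a). For (1) it suffices to show that the tangent fields of the $\cF_t$ have modulus $C\omega_1$, uniformly in $t$. Fix $\epsilon>0$ so small that two points at a small distance $d$ stay within $\sqrt d$ for $\epsilon\log(1/d)$ backward iterates, and let $k=\min\{t,\lfloor\epsilon\log(1/d)\rfloor\}$. Let $\gamma_j$ be the angle between the tangents to $\cF_{t-j}$ at their $j$-th preimages. By (c), $\gamma_{j-1}\le\gamma_j/2+C\omega_1(d)$ for $1\le j\le k$, so $\gamma_0\le2^{-k}\gamma_k+C\omega_1(d)$. If $k=t$, then $\gamma_k\le C\sqrt d$. Otherwise $2^{-k}\le 2d^{\epsilon\log2}$. In both cases $\gamma_0\le C\omega_1(d)$.

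For (2), the points $f^{-j}p$ and $f^{-j}p'$ stay close for $j\le t$. By (b), their chord keeps an angle at least $\alpha$ with $E^u$, and the quotient $d(f^{-j}p,f^{-j}p')/(|f^{-j}\ell|+|f^{-j}\ell'|)$ at least doubles at each step. This quotient is at most $1$ for $j=t$, because the arcs meet.
\end{proof}

\section{Thin slabs}\label{s.slab}

In this section we show that a $u$-saturated set is sparse in a small box if and only if it is sparse in a thin horizontal slice of that box.

Work in a chart of scale $r$ and write $\bar m=m/r^3$. Let $V=\{|w|\le5,\ |u|\le1\}$, and for $U\subset V$ put $U_1=U\cap\{|w|\le1\}$. An \emph{$(L,h)$-slab} is a set
\[
U=\{(w,u)\in V:\phi_-(w)\le u\le\phi_+(w)\},
\]
where $\phi_\pm$ are $1$-Lipschitz with values in $[-1,1]$, and $h/L\le\phi_+-\phi_-\le Lh$ with $r^L\le h\le1$.

\begin{proposition}\label{slab}
For every $L\ge1$ there are $C,r_0>0$ with the following property. If $r<r_0$, $U$ is an $(L,h)$-slab and $B$ is essentially $u$-saturated, then
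\[
\frac{\bar m(B\cap U_1)}h\le C\,\bar m(B\cap V)^{1/2},\qquad
\bar m(B\cap V_1)\le C\Big(\frac{\bar m(B\cap U)}h\Big)^{1/2}.
\]
\end{proposition}

In the proof, constants may depend on $L$. Put $n=\lceil2(L+2)\log(1/r)\rceil$ and $t_l=nl^2$. For $l\ge1$ we have
\begin{equation}\label{gap}
2^{-(t_l-t_{l-1})}\le2^{-nl}\le hr^{2l}.
\end{equation}
A \emph{plaque of level $l$}, for $1\le l\le\infty$, is an arc of $\cF_{t_l}$ that crosses $V$ from bottom to top and whose top endpoint has $|w|\le4$. Plaques are nearly vertical. Let $\pi_l(y)\in\RR^2$ be the top endpoint of the plaque of level $l$ through $y$.

For finite $l$ the foliation $\cF_{t_l}$ is $C^1$. Let $\Pi_l$ be the conditional expectation of $m$ along its plaques, and put
\[
R_l=h^{-1}\Pi_l(1_U).
\]
This is a continuous function, constant on each plaque of level $l$. We call that constant the \emph{weight} of the plaque. An \emph{$l$-chain} is a sequence of at most $3r^{-l}$ plaques, each of level $l$ or $l+1$, and each meeting the next.

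\begin{lemma}\label{chain}
We have $(l+1)^{-C}\le R_l\le(l+1)^C$. The logarithms of the weights of any two plaques in an $l$-chain differ by at most $C/l$, and their top endpoints differ by at most $Cr^l$.
\end{lemma}

\begin{proof}
For a plaque $\ell$, define $Q_j$ as in Lemma \ref{dist} with $J=\ell\cap U$. Then $Q_0$ is comparable to $h$. Since $f$ preserves $m$ and $\cF_0$ is smooth, the weight of a plaque of level $l$ is $h^{-1}Q_{t_l}\exp O(2^{-t_l})$. Moreover,
\[
\sum_{t_{l-1}\le j<t_{l+1}}\frac1{j+\log(1/r)}\le\frac Cl .
\]
Lemma \ref{dist}(1) therefore gives $(l+1)^{-C}\le Q_j/h\le(l+1)^C$ for $j\le t_l$, which proves the first assertion.

Now let $\ell$ have level $l$ or $l+1$. Let $p_1,\dots,p_4$ be the images under $f^{-t_{l-1}}$ of its intersections with the graphs of $-1,\phi_-,\phi_+,1$. By the same estimates, its weight is
\begin{equation}\label{ratio}
\frac1h\,\frac{d(p_2,p_3)}{d(p_1,p_4)}\,\exp O(1/l).
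\end{equation}
Lemma \ref{dist}(2) applies to two points on the same graph. With \eqref{gap}, it shows that passing to the next plaque of a chain moves each $p_i$ by at most $Chr^{2l}d(p_1,p_4)$. Along the whole chain, then, $d(p_1,p_4)$ changes by a bounded factor and each $p_i$ moves by at most $Chr^ld(p_1,p_4)$. Since $d(p_2,p_3)\ge h(l+1)^{-C}d(p_1,p_4)$, the logarithm of the quotient in \eqref{ratio} changes by at most $Cr^l(l+1)^C\le C/l$.

The assertion on top endpoints follows in the same way from Lemma \ref{dist}(2) with $j=0$.
\end{proof}

In particular $|\log R_{l+1}-\log R_l|\le C/l$. These errors are not summable, but we now show that they cancel to first order on average. Let $\chi:\RR^2\to[0,1]$ be Lipschitz, equal to $1$ for $|w|\le2$ and to $0$ for $|w|\ge3$. Put $\chi_l=\chi\circ\pi_l$ and $\Phi(z)=z^2+z^{-1}$.

\begin{lemma}\label{energy}
The integrals $I_l=\int\chi_l\,\Phi(R_l)\,d\bar m$ are bounded by a constant $C$.
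\end{lemma}

\begin{proof}
Fix $l$ and put $K=\lceil r^{-l}\rceil$. We first replace $R_l$ by a function that is almost constant on the plaques of both levels. For $y\in V$ with $|w|\le 7/2$, let $\mu_i(y)$ be the minimum of $\log R_l$ over the points joined to $y$ by an $l$-chain of at most $i$ plaques; thus $\mu_0=\log R_l$. By Lemma \ref{chain}, these chains stay away from $|w|=4$. The functions $\mu_i$ are semicontinuous. Define $S$ by
\[
\log S=\frac1K\sum_{i=0}^{K-1}\mu_i .
\]
Lemma \ref{chain} gives $|\log S-\log R_l|\le C/l$. If $y$ and $y'$ lie on one plaque of level $l$ or $l+1$, then $\mu_{i+1}(y')\le\mu_i(y)$. Hence
\[
\log S(y')-\log S(y)\le\big(\mu_0(y')-\mu_{K-1}(y)\big)/K\le Cr^l .
\]
So the function $H=\chi_l\Phi'(S)$ oscillates by at most $\epsilon_l=C(l+1)^Cr^l$ on each such plaque. The operators $\Pi_l$ are self-adjoint and $\bar m(U)\le Ch$, so
\[
\Big|\int H\,(R_{l+1}-R_l)\,d\bar m\Big|=\frac1h\Big|\int_U(\Pi_{l+1}H-\Pi_lH)\,d\bar m\Big|\le C\epsilon_l .
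\]
The numbers $R_l$, $R_{l+1}$ and $S$ agree up to factors $\exp O(1/l)$, and $z^2\Phi''(z)=2\Phi(z)$. Therefore
\[
\Phi(R_{l+1})\le(1+Cl^{-2})\,\Phi(R_l)+\Phi'(S)(R_{l+1}-R_l).
\]
Multiply by $\chi_l$, integrate, and use $|\chi_{l+1}-\chi_l|\le Cr^l$. This gives $I_{l+1}\le(1+Cl^{-2})I_l+C\epsilon_l$. Since $I_1\le C$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{slab}]
Let $g\ge0$ be continuous and supported in $|w|\le2$. We have $h^{-1}\int_Ug\circ\pi_l\,d\bar m=\int_V(g\circ\pi_l)R_l\,d\bar m$, and the same for $g^2$. The Cauchy--Schwarz inequality and Lemma \ref{energy} give
\[
\frac1h\int_Ug\circ\pi_l\,d\bar m\le C\Big(\int_Vg^2\circ\pi_l\,d\bar m\Big)^{1/2},\qquad
\int_Vg\circ\pi_l\,d\bar m\le C\Big(\frac1h\int_Ug^2\circ\pi_l\,d\bar m\Big)^{1/2}.
\]
By Lemma \ref{dist}(2), $\pi_l\to\pi_\infty$ uniformly, so both inequalities hold for $l=\infty$.

We may assume that $B$ is a union of unstable leaves. For a compact set $B'\subset B\cap V_1$, let $g$ decrease to the indicator of $\pi_\infty(B')$. As $B'\subset\pi_\infty^{-1}\pi_\infty(B')\subset B$, we obtain the required inequalities with $B'$ in place of $B$ on the left. Inner regularity of $m$ finishes the proof.
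\end{proof}

\section{Proof of the main theorem}\label{s.main}

Write $\theta_B(x,r)=r^{-3}\,m\{y\in B:d(x,y)\le r\}$.

\begin{lemma}\label{transport}
For every $\kappa>0$ there are $C$ and $N_0$ with the following property. Suppose that $N\ge N_0$ and that the numbers $r_j=r\lambda^c_j(x)$ are at most $e^{-\kappa N}$ for $0\le j\le N$. Then every doubly saturated set $B$ satisfies
\[
\theta_{f^NB}(f^Nx,r_N/C)\le C\,\theta_B(x,Cr)^{1/4}.
\]
The same statement holds for $f^{-1}$.
\end{lemma}

\begin{proof}
Use the chart of scale $r_j$ at $f^jx$, with directions carried along by $Df$. In these charts $f$ becomes a sequence of maps fixing the origin, with derivatives $\operatorname{diag}(a_j,1,b_j)$ there, where $0<a_j\le1/3$ and $3\le b_j\le C$. Since $f$ is of class $C^{1,\omega_1}$, their derivatives vary by at most $C/N$ on the ball of radius $N$.

Let $U$ be the set of points of $V$ whose successive images $(w_j,u_j)$ satisfy $|u_j|\le1$ for all $j\le N$. As long as $|u_j|\le 1$ we have $1+|w_{j+1}|\le(1+C/N)(1+|w_j|)$, so the $w_j$ stay bounded.

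The maps preserve the cone $|\Delta w|<|\Delta u|$, and on that cone they multiply $\Delta u$ by $b_j+O(1/N)$. By induction on $j$, the set $U$ meets each vertical segment of $V$ in an interval on which $u_N$ increases from $-1$ to $1$. The length of this interval is comparable to
\[
h=\prod_{j<N}b_j^{-1}=\lambda^c_N(x)/\lambda^u_N(x).
\]
Its endpoints are $1$-Lipschitz functions of $w$, because two points of $U$ with $|\Delta w|<|\Delta u|$ have different values of $u_N$. Also $h\ge C^{-N}$, while $r\le e^{-\kappa N}$. So $U$ is an $(L,h)$-slab, with $L$ depending only on $f$ and $\kappa$.

Let $P(\rho)=\{y:d(f^jy,f^jx)\le\rho\lambda_j^c(x)\text{ for }0\le j\le N\}$. Then $P(r/C)\subset U_1$ and $U\subset P(Cr)$. With $v=r^3h$, Proposition \ref{slab} gives a constant $C_1$ such that
\begin{align}
m(B\cap P(r/C_1))/v&\le C_1\,\theta_B(x,C_1r)^{1/2},\label{in}\\
\theta_B(x,r/C_1)&\le C_1\big(m(B\cap P(C_1r))/v\big)^{1/2}.\label{out}
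\end{align}
We may take the same constant for $f^{-1}$. Apply \eqref{out} to $f^{-1}$, the point $f^Nx$, the radius $r_N/C_1^2$ and the essentially $s$-saturated set $f^NB$. The set on its right side is then $f^N(B\cap P(r/C_1))$. The number $v$ is replaced by $C_1^{-6}r_N^3\lambda^s_N/\lambda^c_N$, which is comparable to $v$ because $\lambda^s_N\lambda^c_N\lambda^u_N$ is comparable to $1$. Combining the result with \eqref{in} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{accerg}]
Let $B$ be doubly saturated, with density zero at $x$, and let $y\ne x$ lie in $W^s(x)$. We claim that $B$ has density zero at $y$.

Let $\rho_N$ be the length of the stable arc from $f^Nx$ to $f^Ny$. For $z\in\{x,y\}$, uniform continuity gives $\rho_N\le C(3/2)^N\lambda^s_N(z)$. By (a),
\[
\rho_N\lambda^c_j(z)/\lambda^c_N(z)\le C2^{-N}\qquad(0\le j\le N).
\]
So Lemma \ref{transport} applies at $x$ with $\kappa=1/2$ and with $r$ any fixed multiple of $\rho_N/\lambda^c_N(x)$. It shows that $\theta_{f^NB}(f^Nx,K\rho_N)\to0$ for every $K$. As $d(f^Nx,f^Ny)\le\rho_N$, the same holds at $f^Ny$. The lemma for $f^{-1}$ now gives $\theta_B(y,\rho_N/\lambda^c_N(y))\to0$. These radii tend to zero and consecutive ones are comparable, which proves the claim.

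By symmetry, the set of points where $B$ has density zero is a union of stable leaves and also a union of unstable leaves. By accessibility it is empty or all of $M$. The Lebesgue density theorem then shows that $B$ is conull or null, and Lemma \ref{pinsker} applies.
\end{proof}

Theorem \ref{main} follows from Theorems \ref{accerg} and \ref{fp}.

\section{A time change of the geodesic flow}\label{s.time}

We turn to Theorem \ref{example}, with new notation. The construction has three steps. First we change the speed of the geodesic flow so that, away from a horseshoe, there is a multivalued function $c$ that increases at unit speed. The ambiguity in $c$ lies in a lattice, which gets finer as we approach the horseshoe. Next we divide a neighborhood of the horseshoe into layers, each of which takes a long time to cross. Finally we perturb the time-one map so that an orbit crossing a layer undergoes a prescribed diffeomorphism in the variable $c$. These diffeomorphisms turn a periodic set of values of $c$ into one of smaller period before the finer ambiguity appears, and this produces an invariant set.

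\subsection{The horseshoe}
Let $M=T^1\Sigma$, where $\Sigma$ is a closed orientable hyperbolic surface. Let $X$ generate the geodesic flow $\varphi_t$, and let $\iota$ be the flip $v\mapsto-v$. For a set $K\subset M$ we write $\hat K=K\cup\iota K$. On the universal cover, let $\xi$ and $\eta$ be the forward and backward endpoints of an orbit. The closed form
\[
\sigma=\frac{d\xi\wedge d\eta}{(\xi-\eta)^2}
\]
descends to $M$ and equals $i_X\mathrm{vol}$, where $\mathrm{vol}$ is a Liouville volume form.

\begin{lemma}\label{horseshoe}
There are an integer $b$, with $T=\frac53\log b\ge10$, and a smooth transversal $D$ disjoint from $\iota D$, with the following properties.
\begin{enumerate}
\item $D$ has smooth coordinates $(u,s)\in[-1,1]^2$, where $u$ depends only on $\xi$ and $s$ only on $\eta$.
\item There are disjoint closed intervals $I_1,\dots,I_b$ and disjoint closed intervals $I'_1,\dots,I'_b$ in $(-\frac12,\frac12)$ such that the first return to $\hat D$ maps $I_a\times[-1,1]$ smoothly onto $[-1,1]\times I'_a$. The return times lie in $[0.999T,1.001T]$.
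\item Every unit geodesic segment in $\Sigma$ is crossed transversally by a geodesic of the suspended horseshoe $\Lambda$ defined by these branches.
\end{enumerate}
\end{lemma}

\begin{proof}
The flow has entropy $1$. Forbidding a long word in a Markov coding \cite{bowen2}, we obtain a nowhere dense compact invariant set $\Lambda_0$ of entropy larger than $0.7$, coded by a transitive subshift of finite type. Points asymptotic to orbits of $\Lambda_0$ in both time directions are dense. Choose such a point $x_0\notin\hat\Lambda_0$, so close to a point with dense orbit that a compact piece of its geodesic crosses every unit segment transversally. Let $D$ be a small transversal as in (1), centered at $x_0$.

Given an orbit segment of $\Lambda_0$ of length $t$, shadowing provides an orbit that starts near the center of $D$ and follows the forward orbit of $x_0$ to $\Lambda_0$. It then stays near $\Lambda_0$, follows the given segment, and returns near the center of $D$ along the backward orbit of $x_0$. This takes time $t+O(1)$. For large $t$ the orbit belongs to a full branch as in (2).

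Except near its two ends, this branch keeps a distance from $x_0$ and $\iota x_0$ that does not depend on the size of $D$. So it is a first return when $D$ is small. Separated segments give distinct branches, up to bounded multiplicity, so there are more than $e^{0.65t}$ branches. Keep $b=\lfloor e^{0.6t}\rfloor$ of them. Property (3) holds because the orbits of $\Lambda$ pass close to $x_0$.
\end{proof}

Let $\cT$ be the union of the $b$ closed flow boxes in (2). The \emph{run} of $x\in\cT$ is the maximal orbit segment through $x$ contained in $\cT$. The \emph{crossings} of $x$ are the times at which its run meets $D$. We use the same words in $\iota\cT$.

For $n\ge2$, let $H_n$ be the set of points of $\cT$ with at least $n$ crossings $\le0$ and at least $n$ crossings $\ge0$. It consists of disjoint rectangles in $D$, one for each word of length $2n-2$, joined by flow boxes, one for each word of length $2n-1$. So $\hat H_n$ collapses to a graph and its complement is connected.

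\subsection{The time change}
The following form is a smoothed average of Birkhoff's annuli (see \cite{fried}) over the geodesics of $\Lambda$.

\begin{proposition}\label{beta}
There is a smooth closed 1-form $\beta$ on $M\setminus\hat\Lambda$ such that
\begin{enumerate}
\item $|\nabla^i\mathcal L_X^j\beta|\le C_{ij}\,d(\cdot,\hat\Lambda)^{-i}$ for all $i,j\ge0$;
\item $\beta(X)$ extends to a positive function of class $C^{1+1/10}$ on $M$;
\item for all $n\ge2$, the periods of $\beta$ on $M\setminus\hat H_n$ lie in $b^{-2n}\ZZ$.
\end{enumerate}
\end{proposition}

\begin{proof}
The uniform Bernoulli measure on $\Lambda\cap D$ is a transverse invariant measure. It defines a locally finite $\pi_1(\Sigma)$-invariant measure $\mu$ on the geodesics of the hyperbolic plane.

In the hyperboloid model, a unit tangent vector is a pair $(p,v)$, and $X$ is given by $\dot p=v$, $\dot v=p$. A geodesic is $\ell=e^\perp$, with $e$ a unit spacelike vector determined up to sign. Let $\kappa$ be an even bump function supported in $[-1,1]$ and equal to $1$ near $0$. Put
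\[
z_\ell=\kappa(\langle p,e\rangle)\langle v,e\rangle+i\langle p,e\rangle,\qquad
\beta_0=\frac1{2\pi}\int d\arg z_\ell\;d\mu(\ell).
\]
The closed form $d\arg z_\ell$ does not depend on the sign of $e$, and it vanishes where $|\langle p,e\rangle|\ge1$. In the remaining region, $|z_\ell|$ is comparable to the distance to the two orbits over $\ell$. So $\beta_0$ descends to a smooth closed form on $M\setminus\hat\Lambda$.

Orbits of $\Lambda$ through a ball of radius $r$ share their itinerary for a time $\log(1/r)-C$ in each direction. Since $2\log b/(1.001T)>1.1$, we get
\begin{equation}\label{mass}
\mu\{\ell:|z_\ell(x)|\le r\}\le Cr^{1.1}\qquad(r\le1).
\end{equation}
In particular the integral of $|z_\ell(x)|^{-1}$ over the relevant $\ell$ is bounded in $x$. Near its zero set, $z_\ell$ satisfies a real linear differential equation along $X$. Therefore
\[
|\nabla^i\mathcal L_X^jd\arg z_\ell|\le C_{ij}|z_\ell|^{-i-1},\qquad|\nabla^i(X\arg z_\ell)|\le C_i|z_\ell|^{-i}.
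\]
The first bound gives (1) for $\beta_0$. The second, with \eqref{mass}, shows that $\beta_0(X)$ is $C^1$ on $M$. It also shows that the gradient varies over a distance $d$ by at most $Cd^{1/10}$, since $\int\min\{|z_\ell|^{-1},d|z_\ell|^{-2}\}\,d\mu\le Cd^{1/10}$.

Along an orbit segment, $\arg z_\ell$ increases by $\pi$ if the geodesic crosses $\ell$, and otherwise does not change. This holds up to a bounded error, which occurs only if $\ell$ passes near an endpoint. By Lemma \ref{horseshoe}(3) and compactness, the integral of $\beta_0$ over an orbit segment of length $t$ is thus at least $t/C-C$. For large $t$, the form $\beta_1=\frac1t\int_0^t\varphi_\tau^*\beta_0\,d\tau$ therefore satisfies (1) and (2). It has the same periods as $\beta_0$.

Suppose that an integral cycle in $M\setminus\hat H_n$ bounds an integral 2-chain in $M$. By Stokes' theorem, its period is a signed sum of the intersection numbers of that chain with the two real 1-cycles defined by the Bernoulli measures on $\Lambda$ and $\iota\Lambda$. Each flow box of $\hat H_n$ has transverse measure $b^{1-2n}$. So these 1-cycles are homologous within $\hat H_n$ to $b^{1-2n}$ times integral cycles, and the period lies in $b^{-2n}\ZZ$.

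Finally, choose loops in $M\setminus\hat H_2$ forming a basis of $H_1(M;\mathbb Q)$. Add to $\beta_1$ a small smooth closed form on $M$ so that the periods on these loops become rational. There is a fixed integer $N$ such that $N$ times any loop is homologous in $M$ to an integral combination of the chosen ones. Hence a fixed integer multiple of the resulting form satisfies (3).
\end{proof}

Put $Y=X/\beta(X)$ and $\Omega=\beta(X)\,\mathrm{vol}$. Then $i_Y\Omega=\sigma$, and $\Omega=\beta\wedge\sigma$ off $\hat\Lambda$. The flow of $Y$ is a time change of an Anosov flow, so it is Anosov. Its time-one map $f_0$ is partially hyperbolic, is of class $C^{1+1/10}$, and preserves $\Omega$.

Integrating $\beta$ from a base point outside $\hat H_2$ defines compatible functions
\[
c:M\setminus\hat H_n\to\RR/b^{-2n}\ZZ,\qquad dc=\beta,\qquad Yc=1 .
\]

\section{Layers around the horseshoe}\label{s.layers}

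From now on $k$ is large, and constants do not depend on it. Put
\[
n_k=\lfloor(5/4)^k\rfloor,\qquad\nu_k=\lceil0.51\,n_k\rceil,\qquad q_k=b^{2\nu_k}.
\]
Thus $q_k$ divides $q_{k+1}$, and $c$ is defined modulo $1/q_k$ off $\hat H_{\nu_k}$. For $x\in\hat\cT$, let $E_k(x)$ be the number of crossings of $x$ in the \emph{window} $[-\log q_{k+1},\log q_{k+1}]$. Put $E_k=0$ off $\hat\cT$. We have $\log q_{k+1}=(0.765+o(1))Tn_k$. So a run that covers one half of the window has between $0.76n_k$ and $0.77n_k$ crossings in that half.

\begin{lemma}\label{count}
The functions $E_k$ have the following properties.
\begin{enumerate}
\item Fix $R$. If $E_k(x)\ge0.99n_k$ and $d(y,\varphi_tx)\le R/q_{k+1}$ for some $|t|\le R$, then $|E_k(y)-E_k(x)|\le C(R)$.
\item If $E_{k+1}(x)\ge0.99n_{k+1}$, then $E_k(x)\ge1.03n_k$.
\item $E_k\ge1.015n_k$ on $\hat H_{\nu_k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
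In (1), $x$ has at least $0.2n_k$ crossings in each half of the window, so we may assume $t=0$. The orbits of $x$ and $y$ then stay close on the whole window, except for a bounded time at each end. At a crossing followed by two more, $u$ lies in some $I_a$, at a definite distance from its endpoints. The same holds backwards in time. So within the window each run shares all but boundedly many crossings with the other.

In (2), each half of the larger window contains at least $0.22n_{k+1}\ge0.274n_k$ crossings. If neither half contains more than $0.76n_k$, they all lie in the smaller window. Otherwise $E_k(x)\ge(0.76+0.274)n_k-1$.

Finally, $E_k\ge2\nu_k-1$ on $\hat H_{\nu_k}$, which gives (3).
\end{proof}

Define the \emph{shells} $\cS_k=\{n_k\le E_k<1.01n_k\}$. They are pairwise disjoint by (2).

Let $x\in\cS_k$ and write $q=q_{k+1}$. Lift $x$ to the universal cover and move it by an isometry to a fixed vector with $(\xi,\eta)=(1,-1)$. Put $U=q(\xi-1)$ and $S=q(\eta+1)$, and let $c$ be a real branch of the primitive of $\beta$. The \emph{tube} of $x$ is the set
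\[
|U|\le1,\qquad|S|\le1,\qquad|c-c(x)|\le10 .
\]
By Lemma \ref{count}, $E_k$ varies by at most $C$ on the tube. Also the tube misses $\hat H_{\nu_k}$ and stays at distance at least $1/q$ from $\hat\Lambda$.

Proposition \ref{beta}(1) then has two consequences. First, if $t$ is a smooth time coordinate for $X$, the change from $(U,S,t)$ to $(U,S,c)$ and its inverse have bounded derivatives of each order. Second, $(U,S,qc)$ is a chart with bounded derivatives of each order, in both directions, for the metric in which lengths are multiplied by $q$. We call $(U,S,c)$ the \emph{tube coordinates}. In them $Y=\partial_c$.

\begin{proposition}\label{cutoff}
For each integer $N\in[n_k,1.01n_k]$ there is a smooth closed 2-form $\sigma_N$ on $M$ such that $\sigma_N=0$ where $E_k\le N-5$, and $\sigma_N=\sigma$ where $E_k\ge N+5$. In the tube coordinates of any point of $\cS_k$, the form $q^2\sigma_N$ is uniformly bounded in $C^3$.
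\end{proposition}

\begin{proof}
We construct the form on $\cT$. On $\iota\cT$ we use $-\iota^*$ of it, noting that $\iota^*\sigma=-\sigma$.

Number the crossings of $x$ consecutively as $\tau_j$, with $\tau_j\le0$ exactly when $j\le 0$. Let $(u_j,s_j)$ be the corresponding points of $D$. On the universal cover $\xi=\Xi_j(u_j)$, where $\Xi_j$ depends only on the lift of $D$ being crossed. Let $\chi:\RR\to[0,1]$ be smooth, equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[\frac34,\infty)$. For $j>0$ define a modified endpoint
\[
\xi_j=\Xi_j\Big(\big(1-\chi(|u_j|)\,\chi(\tau_j-\log q)\big)u_j\Big).
\]
For $i\le0$ define $\eta_i$ in the same way from $s_i$ and $-\tau_i$. Write $[\xi',\eta']=d\xi'\wedge d\eta'/(\xi'-\eta')^2$, and set
\[
\alpha_{ij}=[\xi,\eta]-[\xi_j,\eta]-[\xi,\eta_i]+[\xi_j,\eta_i],\qquad
\sigma_N=\sum_{j-i=N}\alpha_{ij}-\sum_{j-i=N+1}\alpha_{ij}.
\]
The sums run over pairs of crossings with $i\le0<j$. By M\"obius invariance these forms descend to $M$. Note that $\alpha_{ij}$ vanishes wherever $\xi_j=\xi$ or $\eta_i=\eta$ locally.

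\emph{Smoothness.} The orbit segments that follow a given word of length $N$ or $N+1$ form an immersed flow box. The corresponding term $\alpha_{ij}$ is a closed form on this box. It vanishes near the sides, where $|u_j|$ or $|s_i|$ exceeds $\frac34$. It also vanishes near the ends, because the box is much longer than $\log q+1$. Hence $\sigma_N$, extended by zero, is a finite sum of smooth closed forms.

\emph{The two constant regions.} A nonzero term has $|\tau_i|,|\tau_j|<\log q+1$. At most $E_k+2$ crossings satisfy this bound, so $\sigma_N=0$ where $E_k\le N-5$.

Now suppose $E_k(x)\ge N+5$. Let $i_0$ and $j_0$ index the second and the next to last crossings in the window, so that $j_0-i_0\ge N+2$. Near $x$, the function $\xi_j$ is constant for $0<j\le j_0$, and $\eta_i$ is constant for $i_0\le i\le0$. Extend the notation by letting $\xi_j$ be constant for $j\le0$ and equal to $\xi$ beyond the last crossing, and likewise for $\eta_i$. This adds only zero terms to the sums: for example, $j\le0$ forces $i\le-N$, and then $\eta_i=\eta$.

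Every pair with $j-i\le N+1$ has $j\le j_0$ or $i\ge i_0$, so $[\xi_j,\eta_i]=0$. Therefore
\[
\sigma_N=\sum_{i\in\ZZ}\big([\xi_{i+N+1},\eta]-[\xi_{i+N},\eta]\big)=[\xi,\eta]=\sigma .
\]

\emph{The bound.} Consider a tube on which $\sigma_N$ is identically neither $0$ nor $\sigma$. There $|E_k-N|\le C$, so each point lies in the support of boundedly many terms. It suffices to bound, for these terms, the derivatives of positive order of $q\xi_j$ and $q\eta_i$ in the coordinates $(U,S,t)$.

Let $\tau$ be the value of $\tau_j$ at the point considered. Then $e^{\tau}(\Xi_j-\Xi_j(0))$ belongs to a bounded family of diffeomorphisms onto their images, since it differs from a fixed parametrization by a M\"obius map of bounded distortion. Also $\tau_j+t$ is a function of $(u_j,\eta)$ with bounded derivatives. Put $\epsilon=e^\tau/q$, so that $\epsilon\le C$. If $\tau<\log q$, then up to an additive constant $q\xi_j=\epsilon^{-1}\Psi(\epsilon U)$, where $\Psi$ has bounded derivatives. If $\tau\ge\log q$, then $\epsilon$ is comparable to $1$, and $u_j$ and $\tau_j$ have bounded derivatives. In both cases the bound holds. The argument for $\eta_i$ is symmetric.
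\end{proof}

Define $Z_N$ by $i_{Z_N}\Omega=\sigma_N$. This vector field preserves $\Omega$. It is bounded in $C^3$ in tube coordinates, because $q^2\Omega=(\xi-\eta)^{-2}dc\wedge dU\wedge dS$.

Let $J_k=\lceil C_0\log k\rceil$, where $C_0$ will be fixed in Lemma \ref{line}. Divide $[n_k,1.01n_k)$ into $J_k$ equal half-open intervals, numbered from left to right. Their preimages under $E_k$ are the \emph{layers} of $\cS_k$. To each layer we attach the average $Z$ of the fields $Z_N$ over the integers $N$ in the middle third of its interval.

On a given tube, all but boundedly many of the $Z_N$ are identically $0$ or identically $Y$. So on each tube there is a constant $\lambda\in[0,1]$ such that
\begin{equation}\label{slow}
\|Z-\lambda Y\|_{C^3}\le C\delta_k,\qquad\delta_k=\frac{\log k}{n_k},
\end{equation}
in tube coordinates. If $E_k(x)$ is within a bounded distance of the left end of the interval, then $Z=0$ on the tube of $x$. If it is within a bounded distance of the right end, then $Z=Y$ there.

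\section{A non-ergodic example}\label{s.example}

We first choose the maps that will act on the variable $c$.

\begin{lemma}\label{line}
If $C_0$ and then $k_0$ are large, there are for $k\ge k_0$ smooth functions $G_k:\RR\to\RR$ and Borel sets $A_k\subset\RR$, both of period $1/q_k$, such that
\begin{enumerate}
\item $|G_k'|\le\frac12$, and $|G_k^{(i)}|\le C_i\,q_{k+1}^{\,i-1}$ for all $i\ge0$;
\item the diffeomorphism $g_k=\mathrm{id}+G_k$ satisfies $g_k^{J_k}(A_k)=A_{k+1}$;
\item $A_{k_0}$ is neither null nor conull.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P_k=\{c:\cos(2\pi q_kc)>0\}$ and $q=q_{k+1}$. Choose a smooth function $\epsilon_k:\RR\to[-1,1]$ of period $1/q_k$, with $|\epsilon_k'|\le2q$ and $|\epsilon_k^{(i)}|\le C_iq^i$. We require it to equal $-1$ on $P_k$ and $1$ off $P_k$, except within $1/q$ of $\partial P_k$. Then
\[
G_k(c)=\frac{\epsilon_k(c)\sin(2\pi qc)}{20q}
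\]
satisfies (1), and $g_k$ preserves each cell $[i/q,(i+1)/q]$.

On all but a fraction $Cq_k/q$ of the cells, $\epsilon_k$ is constant, and $g_k$ is a rescaled copy of one of two fixed maps. Their fixed points are the endpoints and the midpoint of the cell, and all are hyperbolic. The endpoints attract in the cells inside $P_k$, and the midpoint attracts in the cells outside $P_k$. So if $C_0$ is large, $g_k^{-J_k}(P_{k+1})\triangle P_k$ has relative measure at most $k^{-2}$ in each of these cells.

Let $\Phi_k=g_{k-1}^{J_{k-1}}\circ\dots\circ g_{k_0}^{J_{k_0}}$, with $\Phi_{k_0}=\mathrm{id}$. This is a composition of at most $k^2$ maps. Hence $(\Phi_k^{-1})'\le2^{k^2}$, and $\log(\Phi_k^{-1})'$ has Lipschitz constant at most $C^{k^2}q_k$. As $q_k/q\le e^{-n_k/10}$, the distortion of $\Phi_k^{-1}$ on each cell is at most $2$, and the images of the exceptional cells have measure less than $k^{-2}$ in $[0,1]$. Thus
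\[
\big|[0,1]\cap\big(\Phi_{k+1}^{-1}P_{k+1}\,\triangle\,\Phi_k^{-1}P_k\big)\big|\le3k^{-2}.
\]
For large $k_0$, the set $A_{k_0}=\liminf_i\Phi_i^{-1}P_i$ therefore has measure close to $\frac12$ in $[0,1]$. Put $A_k=\Phi_k(A_{k_0})$, so that (2) holds. This set has period $1/q_k$ because $\Phi_k\Phi_i^{-1}P_i$ does for every $i\ge k$.
\end{proof}

Now fix a layer of $\cS_k$ with its field $Z$, and write $G=G_k$ and $q=q_{k+1}$. The function $G(c)$ is single valued off $\hat H_{\nu_k}$. On the tubes of the points of the layer we define two maps:
\begin{itemize}
\item $h(y)$ is the image of $y$ under the flow of $Z$ at time $G(c(y))$;
\item $F(y)$ is the image of $y$ under the time-one map of the field
\[
Y_p=\frac{Y+pZ}{1+p\,\beta(Z)},
\]
where $p$ is the constant $G'(c(y))$.
\end{itemize}
The denominator is bounded away from zero by \eqref{slow}. Neither map depends on the choice of tube. In the next lemma we embed $M$ in a Euclidean space in order to subtract maps.

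\begin{lemma}\label{perturb}
Near each point of the layer, $f=h\circ F\circ h^{-1}$ is well defined and has the following properties.
\begin{enumerate}
\item $\|D^i(f-f_0)\|\le C\delta_kq^{i-1}$ for $i=0,1,2$.
\item $f$ preserves $\Omega$, and $c\circ h^{-1}\circ f=c\circ h^{-1}+1$.
\item If $Z=0$ on the tube, then $h=\mathrm{id}$ and $f=f_0$. If $Z=Y$ on the tube, then $c\circ h=g_k\circ c$ and $f=f_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use the coordinates $(U,S,\zeta)$ with $\zeta=qc$. In them $f_0$ is the translation $\zeta\mapsto\zeta+q$. The function $\Gamma(\zeta)=qG(\zeta/q)$ is invariant under this translation and is bounded with all its derivatives.

By \eqref{slow}, $Z/q$ is $C\delta_k$-close to $\lambda\partial_\zeta$ in $C^3$. So $h$ is $C\delta_k$-close in $C^2$ to
\[
h_0(U,S,\zeta)=(U,S,\zeta+\lambda\Gamma(\zeta)).
\]
The map $h_0$ commutes with $f_0$, and both it and its inverse have bounded derivatives. In particular $h$ is a diffeomorphism onto its image away from the boundary of the tube, and $h^{-1}$ denotes its inverse there.

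In tube coordinates $Y_p-\partial_c$ has no $\partial_c$ component, and it is $O(\delta_k)$ in $C^3$ jointly in the point and in $p$. Since $p=\Gamma'(\zeta)$ has bounded derivatives in $\zeta$, the map $F$ is $C\delta_k$-close to $f_0$ in $C^2$ in the coordinates $(U,S,\zeta)$. Hence $f$ is $C\delta_k$-close in $C^2$ to $h_0f_0h_0^{-1}=f_0$. Undoing the scaling by $q$ gives (1).

Since $Z$ preserves $\Omega$,
\[
h^*\Omega=\big(1+G'(c)\beta(Z)\big)\Omega=dc\wedge\big(\sigma+G'(c)\,i_Z\Omega\big).
\]
For constant $p$, the form $\sigma+p\,i_Z\Omega$ is closed and has $Y_p$ in its kernel, so the flow of $Y_p$ preserves it. The map $F$ carries the surface $\{c=a\}$ to $\{c=a+1\}$ by this flow, with $p=G'(a)=G'(a+1)$. Thus $F$ preserves $h^*\Omega$ and $c\circ F=c+1$. This proves (2).

In both cases of (3), $Y_p=Y$ and $h=h_0$, with $\lambda=0$ or $\lambda=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{example}]
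Define $f$ by Lemma \ref{perturb} on every layer of every shell $\cS_k$ with $k\ge k_0$, and let $f=f_0$ elsewhere. By Lemma \ref{count}(1), case (3) of Lemma \ref{perturb} applies near the boundary of each layer. So
\[
f=f_0+\sum_{k\ge k_0}\Delta_k,\qquad\|D^i\Delta_k\|\le C\delta_k\,q_{k+1}^{\,i-1}\quad(i=0,1,2),
\]
where $\Delta_k$ is smooth and supported in $\cS_k$. The series converges in $C^1$, and its sum is $C^1$ small when $k_0$ is large. Then $f$ is a partially hyperbolic diffeomorphism isotopic to $f_0$, and hence to the identity. It preserves $\Omega$, because the maps given by the partial sums do.

\emph{Regularity.} For points at a small distance $d$,
\[
\|Df(x)-Df(y)\|\le Cd^{1/10}+C\sum_k\delta_k\min\{1,q_{k+1}d\}.
\]
Let $K$ be the first index with $q_{K+1}\ge d^{-1/2}$. The terms with $k<K$ contribute at most $C\sqrt d$, and the others at most $C\delta_K$. Since $n_K$ is comparable to $\log(1/d)$, the index $K$ is comparable to $\log\log(1/d)$. So $\delta_K\le C\omega_*(d)$, and $f$ is of class $C^{1,\omega_*}$.

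\emph{The invariant set.} A point $x\notin\hat\Lambda$ has finitely many crossings on at least one side. So there is a least $k=k(x)\ge k_0$ with $E_k(x)<1.01n_k$. By Lemma \ref{count}(3), $c(x)$ is defined modulo $1/q_k$. Define a Borel set $A\subset M\setminus\hat\Lambda$ by two rules:
\begin{enumerate}
\item[(i)] if $E_k(x)<n_k$, then $x\in A$ when $c(x)\in A_k$;
\item[(ii)] if $x$ is in the $j$-th layer of $\cS_k$, then $x\in A$ when $c(h^{-1}x)\in g_k^{j-1}(A_k)$, where $h$ is the map of that layer.
\end{enumerate}
By Lemma \ref{count}(2), $k(x)=k$ for every $x\in\cS_k$.

By Lemma \ref{perturb}(3), rule (ii) reads $c\in g_k^{j-1}(A_k)$ when $E_k$ is within a bounded distance of the left end of the $j$-th interval. Near the right end it reads $c\in g_k^j(A_k)$. So the rules of consecutive layers agree near their common end. Just below the first layer, Lemma \ref{count}(2) shows that rule (i) applies with index $k$. Just above the last layer, it shows that rule (i) applies with index $k+1$. These also agree with rule (ii), because $g_k^{J_k}(A_k)=A_{k+1}$.

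Consequently, if $x$ or $f(x)$ lies in a layer, the rule of that layer decides membership for both points. Lemma \ref{perturb}(2) then gives $x\in A\Leftrightarrow f(x)\in A$, since all our subsets of $\RR$ have period $1$.

If neither point lies in a layer, then $f(x)=f_0(x)$. By parts (1) and (3) of Lemma \ref{count}, $k(f(x))=k(x)$, and the orbit segment between the two points misses $\hat H_{\nu_{k(x)}}$. So $c(f(x))=c(x)+1$, and rule (i) gives the same conclusion. Thus $A$ is invariant.

Outside $\hat\cT$ we have $A=\{c\in A_{k_0}\}$. Take a fixed ball there. On it $c$ is a submersion, and for large $k_0$ its range contains a full period of $A_{k_0}$. So $A$ is neither null nor conull, and $f$ is not ergodic.

\emph{Conclusion.} The density of $\Omega$ is of class $C^{1+1/10}$. Moser's argument \cite{moser} gives a $C^{1+1/10}$ diffeomorphism taking $\Omega$ to a constant multiple of $\mathrm{vol}$. Conjugating $f$ by it makes the invariant volume smooth and keeps all the other properties. The resulting map is isotopic to the identity, so it lifts to every finite cover, where it is still not ergodic. It is accessible by Theorem \ref{fp}.
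\end{proof}

\begin{thebibliography}{BFFP}

\bibitem[BFFP]{bffp} T.~Barthelm\'e, S.~Fenley, S.~Frankel and R.~Potrie, \emph{Partially hyperbolic diffeomorphisms homotopic to the identity in dimension 3, Part II: Branching foliations}, Geom. Topol. 27 (2023).

\bibitem[Bo1]{bowen1} R.~Bowen, \emph{A horseshoe with positive measure}, Invent. Math. 29 (1975).

\bibitem[Bo2]{bowen2} R.~Bowen, \emph{Symbolic dynamics for hyperbolic flows}, Amer. J. Math. 95 (1973).

\bibitem[Br]{brown} A.~Brown, \emph{Smoothness of stable holonomies inside center-stable manifolds and the $C^2$ hypothesis in Pugh--Shub and Ledrappier--Young theory}, arXiv:1608.05886.

\bibitem[BW]{bw} K.~Burns and A.~Wilkinson, \emph{On the ergodicity of partially hyperbolic systems}, Ann. of Math. 171 (2010).

\bibitem[DGT]{dgt} N.~Ding, S.~Gan and Y.~Tong, \emph{SRB measures for $C^{1+\mathrm{Dini}}$ diffeomorphisms}, arXiv:2607.13530.

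\bibitem[FP1]{fp1} S.~Fenley and R.~Potrie, \emph{Ergodicity of partially hyperbolic diffeomorphisms in hyperbolic 3-manifolds}, Adv. Math. 401 (2022).

\bibitem[FP2]{fp2} S.~Fenley and R.~Potrie, \emph{Accessibility and ergodicity for collapsed Anosov flows}, arXiv:2103.14630.

\bibitem[FP3]{fp3} S.~Fenley and R.~Potrie, \emph{Partially hyperbolic diffeomorphisms, ergodicity, and transverse foliations in dimension 3}, arXiv:2510.15176.

\bibitem[Fr]{fried} D.~Fried, \emph{Transitive Anosov flows and pseudo-Anosov maps}, Topology 22 (1983).

\bibitem[FU]{fu} Z.~Feng and R.~Ures, \emph{Accessibility of collapsed Anosov flows}, arXiv:2611.06210.

\bibitem[GPS]{gps} M.~Grayson, C.~Pugh and M.~Shub, \emph{Stably ergodic diffeomorphisms}, Ann. of Math. 140 (1994).

\bibitem[HRU]{hru} A.~Hammerlindl, J.~Rodriguez Hertz and R.~Ures, \emph{Ergodicity and partial hyperbolicity on Seifert manifolds}, arXiv:1907.04755.

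\bibitem[J\"O]{jo} A.~Johansson and A.~\"Oberg, \emph{Square summability of variations of $g$-functions and uniqueness of $g$-measures}, Math. Res. Lett. 10 (2003).

\bibitem[Mo]{moser} J.~Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. 120 (1965).

\bibitem[OR]{odr} F.~Oliveira and L.~F.~C.~da Rocha, \emph{Minimal non-ergodic $C^1$-diffeomorphisms of the circle}, Ergodic Theory Dynam. Systems 21 (2001).

\bibitem[Qu]{quas} A.~Quas, \emph{Non-ergodicity for $C^1$ expanding maps and $g$-measures}, Ergodic Theory Dynam. Systems 16 (1996).

\bibitem[Ro]{rokhlin} V.~A.~Rokhlin, \emph{Lectures on the entropy theory of measure-preserving transformations}, Russian Math. Surveys 22 (1967).

\bibitem[RRU]{rru} F.~Rodriguez Hertz, M.~A.~Rodriguez Hertz and R.~Ures, \emph{Accessibility and stable ergodicity for partially hyperbolic diffeomorphisms with 1D-center bundle}, Invent. Math. 172 (2008).

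\bibitem[RY]{ry} C.~Robinson and L.-S.~Young, \emph{Nonabsolutely continuous foliations for an Anosov diffeomorphism}, Invent. Math. 61 (1980).

\end{thebibliography}

\end{document}
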